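\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bC}{\mathbf C}
\newcommand{\bK}{\mathbf K}
\newcommand{\bT}{\mathbf T}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\Div}{div}

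\title[Finiteness of isoperimetric clusters in dimension four]{Finiteness of the types of isoperimetric clusters in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $N$, the isoperimetric $N$-clusters of $\R^4$ form finitely many classes modulo bi-Lipschitz homeomorphisms of $\R^4$, with no restriction on the prescribed volumes. We also bound the topology of their singularities: a minimizing cone in $\R^4$ cuts the unit sphere into at most $270$ cells, each cell is a ball with at most $22$ vertices, and the numbers of cells and vertices determine the density up to a factor $8/7$.

The method applies to almost minimizers, for which dimension four is the threshold. In $\R^4$ they are locally homeomorphic to cones, while in $\R^5$ an interface can have infinitely many components accumulating at an interior point.
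\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the solutions of the partitioning problem
\begin{equation}\label{e:iso}
I(m)=\inf\big\{P(\E):\ \E\text{ is an $N$-cluster in $\R^n$ with volumes } m\big\},\qquad m\in(0,\infty)^N .
\end{equation}
Almgren proved that they exist, and asked for a reasonable classification of them as $m$ varies \cite[VI.1(6)]{Alm}. For $n=2,3$, Cicalese, Leonardi and Maggi \cite{CLM,LM} showed that only finitely many types occur when $m$ stays in a compact set. Colombo and Spolaor \cite{CS} gave a short proof of this fact for homeomorphism types, by counting the points of the lowest stratum
\[
\Sigma^0(\partial\E)=\{x\in\partial\E:\ \text{no tangent cone at $x$ splits off a line}\}.
\]
Both approaches rely on the complete list of minimizing cones, due to Taylor \cite{Tay} when $n=3$. In a different direction, the minimizers with $N\le n+1$ are identified as standard bubbles in recent preprints, see \cite{ZW,Sul}.

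In dimension four, the description of the cones and of the singular set is raised as an open problem in \cite{CS}. Since then, Colombo, Edelen and Spolaor \cite{CES} have proved that, outside the discrete set $\Sigma^0(\partial\E)$, a minimizer is a $C^{1,\mu}$ perturbation of a hyperplane, of $\bY\times\R^2$ or of $\bT\times\R$. Here $\bY\subset\R^2$ is the triple junction and $\bT\subset\R^3$ is the tetrahedral cone. At points of $\Sigma^0$ two minimizing cones are known, built on the simplex \cite{LaMo} and on the hypercube \cite{Bra}. The other polyhedral candidates are excluded in \cite{Val}, partly by numerical computation, but cones with curved faces have not been classified. Moreover a point of $\Sigma^0$ need not persist under perturbation, so that nearby minimizers may have different topology.

Our main result answers Almgren's question in $\R^4$, in the sense of \cite{CS}, for all volumes at once.

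\begin{theorem}\label{t:main}
For every $N$ there is a finite family of $N$-clusters in $\R^4$ with the following property. For every $m\in(0,\infty)^N$, every solution $\E$ of \eqref{e:iso} in $\R^4$ is mapped, chamber by chamber, onto a member of the family by a bi-Lipschitz homeomorphism of $\R^4$ which is a $C^1$ diffeomorphism outside a finite set. Moreover $\cH^0(\Sigma^0(\partial\E))\le C(N)$.
\end{theorem}

The Lipschitz constants depend on $\E$, as they must when the ratios of the volumes degenerate. The proof does not need a list of the minimizing cones, and we do not obtain one. We can, however, bound their topology explicitly. Given a minimizing cone $\bC$ in $\R^4$, call \emph{cells} the components of $\Sp^3\setminus\partial\bC$, and \emph{vertices} the points of $\Sp^3$ where $\partial\bC$ is modeled on $\bT\times\R$.

\begin{theorem}\label{t:cones}
Let $\bC$ be a minimizing cone in $\R^4$ with $\partial\bC\neq\emptyset$, having $c$ cells and $v$ vertices. Then $c\le270$, and the closure of each cell is a topological ball containing at most $22$ vertices. Setting
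\[
\sigma=3\arccos\tfrac13-\pi,\qquad \Theta_\flat=\frac c2-\frac{\sigma v}{2\pi},
\]
the density of $\bC$ satisfies $\Theta_\flat\le\Theta_{\bC}(0)\le\frac87\Theta_\flat$. Equality holds on the left if and only if $\bC$ is polyhedral.
\end{theorem}

The arguments behind Theorem~\ref{t:main} apply to $(\Lambda,\alpha)$-minimizers, which minimize perimeter in each ball of radius $r$ up to an error $\Lambda r^{n-1+\alpha}$. The case $\alpha=1$ is the class considered in \cite{CS}. For $\alpha<1$ we find the exact dimension where the theory stops.

\begin{theorem}\label{t:threshold}
{\rm(i)} Let $\alpha\in(0,1]$. A $(\Lambda,\alpha)$-minimizer in an open set of $\R^4$ has a unique tangent cone at each point, and near that point it is the image of the cone under a bi-Lipschitz homeomorphism. The $(\Lambda,\alpha)$-minimizing $N$-clusters of $\R^4$ contained in a given ball form finitely many classes, as in Theorem~\ref{t:main}.

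{\rm(ii)} Let $\alpha\in(0,1)$ and $n\ge5$. For some $\Lambda$ there is a $(\Lambda,\alpha)$-minimizing partition of $\R^n$ into eight chambers, one of whose interfaces has infinitely many components accumulating at $0$. No local homeomorphism fixing $0$ maps its chambers to cones.
\end{theorem}

Theorems~\ref{t:cones} and \ref{t:threshold}(i) immediately give the following.

\begin{corollary}
At most $270$ chambers of an isoperimetric cluster in $\R^4$ meet at a point. The closure of each bounded chamber is obtained from a compact topological $4$-manifold with boundary by identifying finitely many boundary points.
\end{corollary}

Whether Theorem~\ref{t:main} holds for $n\ge5$ remains open, as does the case $\alpha=1$ of Theorem~\ref{t:threshold}(ii). The latter statement is in the spirit of Simon's examples of stable hypersurfaces with arbitrary singular sets \cite{Sim23}, although the construction is much softer.

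\medskip

The scheme of the proof of Theorem~\ref{t:main} is that of Edelen's finiteness theorem for minimal hypersurfaces in $8$-manifolds \cite{Ede}. One argues by induction on the density, and a \L ojasiewicz--Simon inequality \cite{Sim83} prevents the cone from drifting along a neck. Two further ingredients are needed. The first is such an inequality for links with triple curves and tetrahedral points, where the curvature may be unbounded (Proposition~\ref{p:loj}). As is done for networks in \cite{PP}, we make the tangential displacement a linear function of the normal one. The second is an almost minimality property, uniform in $m$, which lets us add the number of collapsing chambers to the induction (Proposition~\ref{p:volumes}).

Theorem~\ref{t:cones} combines stability with the Gauss--Bonnet formula, in the manner of Schoen and Yau \cite{SY}. The second variation at triple junctions is taken in the form found in \cite{GW}, and it is tested on piecewise constant functions as in \cite{MN}.

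\section{Notation and preliminaries}

A \emph{partition} of an open set $\Omega\subset\R^n$ is a family $\E=\{\E(h)\}_{h=0}^N$ of sets of locally finite perimeter, the chambers, which partition $\Omega$ up to a null set. It is an $N$-\emph{cluster} if $\Omega=\R^n$ and $\E(1),\dots,\E(N)$ are bounded. We set $P(\E;A)=\frac12\sum_hP(\E(h);A)$, denote by $\partial\E$ the support of this measure and by $\nu$ a unit normal, and write $d(\E,\F;A)$ for the volume of the set of points of $A$ where $\E$ and $\F$ have different labels. The closure $\overline{\E(h)}$ is always the support of $1_{\E(h)}$. Constants may depend on $N$ and $\alpha$.

\begin{definition}
The partition $\E$ is \emph{$\omega$-minimizing in $B=B_r(x)$} if
\[
P(\E;B)\le P(\F;B)+\omega\, r^{n-1}
\]
whenever $\F=\E$ outside a compact subset of $B$. It is \emph{$(\Lambda,\alpha)$-minimizing in $\Omega$} if this holds with $\omega=\Lambda r^\alpha$ for all $B_r(x)\subset\Omega$. It is \emph{strongly $\lambda$-minimizing in $B$} if the inequality holds with the error $\lambda\, d(\E,\F;B)$.
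\end{definition}

We use the standard compactness properties of these classes \cite[Chapters 21 and 29]{Mag}. If $\omega_j\to\omega$, a sequence of $\omega_j$-minimizers in $B_r$ subconverges in $L^1_{\rm loc}$ to an $\omega$-minimizer, and at most $\omega r^{n-1}$ of perimeter is lost in the interior.

From now on $n=4$, except in Theorem~\ref{t:known}(a), Lemma~\ref{l:infil} and Section~\ref{s:five}. Put $M(\E,x,r)=r^{-3}P(\E;B_r(x))$. If $\E$ is $\omega(r)$-minimizing in $B_r$, with $\omega$ piecewise continuous, comparison with cones gives the monotonicity formula
\begin{equation}\label{e:mono}
M(\E,0,r_2)-M(\E,0,r_1)\ \ge\ \frac12\int_{\partial\E\cap (B_{r_2}\setminus B_{r_1})}\frac{|x\cdot\nu|^2}{|x|^5}\ -\ 3\int_{r_1}^{r_2}\omega(r)\frac{dr}r .
\end{equation}
Hence the blow-ups of a $(\Lambda,\alpha)$-minimizer are minimizing cones. Except in Theorem~\ref{t:cones}, we omit the normalizing factor $4\pi/3$ and call $M(\E,x,0^+)$ the density. It is upper semicontinuous in $x$ and under convergence of $(\Lambda,\alpha)$-minimizers.

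Given functions $u=(u_i)$ indexed by some of the labels, let $\cP(u)$ be the partition with chambers $\{u_i>u_k\ \forall k\ne i\}$. Unused labels can be given very negative values. A \emph{Plateau partition} is one of the form $\cP(\ell)$, where $\ell$ consists of at most four affine functions and $|\nabla\ell_i-\nabla\ell_k|=1$ for $i\neq k$. Its boundary is empty, or congruent to a hyperplane, to $\bY\times\R^2$ or to $\bT\times\R$. By Taylor's classification \cite{Tay}, which applies to partitions by \cite{LM}, a minimizing cone in $\R^4$ that splits off a line is a Plateau partition. In particular $\Sigma^0(\partial\bC)\subset\{0\}$ for every minimizing cone $\bC$.

\begin{theorem}\label{t:known}
There are $\eta_0,\mu,C>0$ such that the following holds if $\F$ is strongly $\eta_0$-minimizing in $B_1$.
\begin{itemize}
\item[(a)] If $|\F(h)\cap B_1|\le\eta_0$, then $|\F(h)\cap B_{1/2}|=0$.
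\item[(b)] If $d(\F,\bZ;B_1)\le\eta_0$ for a Plateau partition $\bZ$, then for each $\tau\le\frac12$ there is a Plateau partition $\bZ'$ with $d(\F,\bZ';B_\tau)\le C\tau^{4+\mu}$.
\end{itemize}
\end{theorem}

Part (a) is the infiltration lemma, see \cite[Lemma 30.2]{Mag} and \cite[Section 4]{CLM}. Part (b) follows from the $\eps$-regularity theorems of Allard \cite{All}, Simon \cite{Sim93} and Colombo--Edelen--Spolaor \cite[Section 3]{CES}. They apply because $\partial\F$ has bounded mean curvature and is a union of boundaries, and they state that $\partial\F$ is a $C^{1,\mu}$ perturbation of $\partial\bZ$, with uniform bounds.

We transfer these results to almost minimizers by penalization, as in \cite{CL}. Let $\E$ be $\omega$-minimizing in $B_2$, and let $\F$ minimize $P+\sqrt\omega\,d(\cdot,\E)$ among the partitions equal to $\E$ outside $B_1$. Then
\begin{equation}\label{e:pen}
\F\text{ is strongly $\sqrt\omega$-minimizing in }B_1,\qquad d(\E,\F;B_1)\le C\sqrt\omega .
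\end{equation}

\begin{lemma}\label{l:infil}
There is $\eta>0$ such that, if $\E$ is $(\eta,\alpha)$-minimizing in $B_1$ and $|\E(h)\cap B_1|\le\eta$, then $|\E(h)\cap B_{1/2}|=0$.
\end{lemma}

\begin{proof}
Let $x\in B_{1/2}$ and $r\le1/4$. By \eqref{e:pen} and Theorem~\ref{t:known}(a), the bound $|\E(h)\cap B_r(x)|\le\eta_0r^n/2$ implies $|\E(h)\cap B_{r/2}(x)|\le C(\eta r^\alpha)^{1/2}r^n$. For small $\eta$ this can be iterated from $r=1/4$, so $\E(h)$ has Lebesgue density zero at $x$.
\end{proof}

A $C^1$ map $u=(u_i)$ is \emph{regular} if at each point at most four of the $u_i$ attain $\max_ku_k$, and their gradients are affinely independent. We then say that $u$ \emph{defines} $\cP(u)$. A sequence $\E_j$ \emph{converges smoothly} to $\E$ if locally $\E_j=\cP(u^j)$ and $\E=\cP(u)$, with $u$ regular and $u^j\to u$ in $C^1$.

\begin{lemma}\label{l:maps}
Let $u$ be regular in $\Omega$ and let $K\subset\Omega$ be compact.
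\begin{itemize}
\item[(a)] Regular maps defining the same partition can be glued by a partition of unity into a regular map defining that partition.
\item[(b)] If $u',u''$ are $C^1$-close to $u$ and coincide outside $K$, then a compactly supported $C^1$ diffeomorphism of $\Omega$ maps $\cP(u')$ to $\cP(u'')$. It tends to the identity in $C^1$ as $u',u''\to u$.
\item[(c)] If $\E_j\to\cP(u)$ smoothly, then near $K$ we have $\E_j=\Phi_j(\cP(u))$ with $\Phi_j\to{\rm id}$ in $C^1$. In particular $\E_j$ is defined there by maps converging in $C^1$ to the given $u$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The labels attaining the maximum at $x$ are those of the chambers whose closure contains $x$. For these labels, the vectors $\nabla u_i(x)-\nabla u_k(x)$ are determined by the partition up to positive factors. The factors coincide, because any three of the gradients form a nondegenerate triangle. All this is preserved by convex combinations with variable coefficients.

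(b) Passing from $u'$ to $u''$ in finitely many steps, we may assume that $K$ is a small ball around a point $x$. Only the labels $i_0,\dots,i_q$ which are maximal for $u$ at $x$ matter. Complete the functions $u_{i_l}-u_{i_0}$ to a chart by adding linear functions. Using $u'$, $u''$ and the same linear functions, we get two charts $\psi',\psi''$ which agree outside $K$ and map the two partitions to the same linear one. The diffeomorphism is $(\psi'')^{-1}\circ\psi'$.

(c) This follows from (a) and (b), after cutting off $u^j$ towards its limit away from $K$.
\end{proof}

We write $S_{ik}=\overline{\E(i)}\cap\overline{\E(k)}$, and $\nu_{ik}$ for the unit normal pointing into $\E(k)$.

\begin{proposition}\label{p:smooth}
There is $\beta>0$ with the following property. Let $\E_j$ be $(\Lambda,\alpha)$-minimizing in $\Omega$ and converge to $\E$ in $L^1_{\rm loc}$. Then a subsequence converges smoothly in $\Omega\setminus\Sigma^0(\partial\E)$. In this open set, $\E$ is defined by a map $u\in C^{1,\beta}_{\rm loc}$ with
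\begin{equation}\label{e:normal}
\nabla u_k-\nabla u_i=\nu_{ik}\quad\text{on }S_{ik}.
\end{equation}
\end{proposition}

\begin{proof}
Dilate around a point outside $\Sigma^0(\partial\E)$. Given $\eps>0$, we may then assume that $\E$, and $\E_j$ for large $j$, are $(\eps,\alpha)$-minimizing in $B_2$ and at distance at most $\eps$ from a Plateau partition $\cP(\ell)$ with $\ell$ linear. By Lemma~\ref{l:infil}, only the labels of $\ell$ occur in $B_1$. It suffices to show that any such partition is defined, in a fixed ball, by a map which is $C^{1,\beta}$-close to $\ell$ and satisfies \eqref{e:normal}. The Arzel\`a--Ascoli theorem and Lemma~\ref{l:maps}(a) then conclude.

Let $e(y,r)$ be the infimum of $r^{-4}d(\E,\bZ;B_r(y))$ over Plateau partitions $\bZ$. By \eqref{e:pen} and Theorem~\ref{t:known}(b),
\[
e(y,r)<\eta_0/2\quad\Longrightarrow\quad e(y,\tau r)\le C\tau^\mu+C\tau^{-4}(\eps r^\alpha)^{1/2}\quad\text{for all }\tau\le\tfrac12 .
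\]
For a small fixed $\tau_0$ and small $\eps$, the hypothesis propagates to all radii $\tau_0^k$. Choosing $\tau=r^{\alpha/16}$ at these radii, we see that $e(y,r)$ is bounded by a multiple of a positive power of $r$. Also $e(y,r)\le\eps r^{-4}$. Hence $e(y,r)\le(\delta r^\beta)^4$ for some $\beta>0$, where $\delta\to0$ as $\eps\to0$. By Lemma~\ref{l:infil}, in $B_{r/2}(y)$ the partition $\E$ agrees with a Plateau partition outside the $C\delta r^{1+\beta}$-neighborhood of the boundary of the latter.

If two chambers of a Plateau partition meet $B_{2r}(y)$, their interface contains a disc of radius $r$, at distance at least $r$ from the other chambers, inside $B_{C_0r}(y)$. So if $\E(i)$ and $\E(k)$ meet a small ball $B=B_r(y)$, then $S_{ik}$ meets $B'=B_{2C_0r}(y)$. For the same reason, approximations at comparable scales have almost the same $ik$-interface. Summing over dyadic scales, we obtain unit vectors $\nu_{ik}(z)$ for $z\in S_{ik}$, and an affine map $\ell^B$ for each $B$, such that
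\begin{equation}\label{e:jets}
|(\ell^B_k-\ell^B_i)(z)|+r\,|\nabla(\ell^B_k-\ell^B_i)-\nu_{ik}(z)|\le C\delta r^{1+\beta}\qquad\text{for }z\in S_{ik}\cap B',
\end{equation}
for all $i,k$ whose chambers meet $B$.

Number the labels of $\ell$ from $1$ and set $u_1=\ell_1$. Suppose that $u_1,\dots,u_{k-1}$ have been constructed, that they agree on their interfaces and satisfy \eqref{e:normal}. On $S_{ik}$, for $i<k$, prescribe $u_k=u_i$ and $\nabla u_k=\nabla u_i+\nu_{ik}$. Let $B$ contain a point of $S_{ik}$ and a point of $S_{lk}$. Applying \eqref{e:jets} at a point of $S_{il}\cap B'$, we see that the jets of $u_i-\ell_i^B$ and $u_l-\ell^B_l$ agree on $B$ up to errors of the size in \eqref{e:jets}. Together with \eqref{e:jets} for $ik$ and $lk$, this is Whitney's compatibility condition. Whitney's theorem gives $u_k$ with $\|u_k-\ell_k\|_{C^{1,\beta}}\le C\delta$ in a fixed ball.

Now $\partial\E\subset\bigcup_{i\ne k}\{u_i=u_k\}$. Near the origin, the components of the complement of this union correspond to the orderings of the $u_i$. On each of them $\E$ has a single label. This label is the maximal one, because $\E$ is close to $\cP(\ell)$. Thus $\E=\cP(u)$.
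\end{proof}

Applied to blow-ups, the proposition shows that $\Sigma^0(\partial\E)$ is locally finite. It also shows that each minimizing cone $\bC$ is defined in $\R^4\setminus\{0\}$ by a $1$-homogeneous map $u^{\bC}\in C^{1,\beta}_{\rm loc}$ satisfying \eqref{e:normal}. We fix such a map and put
\[
A=\{e^{-3}<|x|<e^3\},\qquad A_1=\{e^{-1}<|x|<1\}.
\]
We say that $\E$ is \emph{$\eps$-close to $\bC$ at scale $r$} if $\E/r$ is defined in $A$ by a map $u$ with $\|u-u^{\bC}\|_{C^1(A)}\le\eps$.

\section{Proofs}

We first prove three propositions: the almost minimality uniform in the volumes, the \L ojasiewicz inequality, and its consequence for necks. The proofs of the theorems follow.

\subsection{Almost minimality for arbitrary volumes}

We say that a partition $\E$ of $\R^4$ is \emph{controlled} by the \emph{marked balls} $B^1,\dots,B^k$, of radii $s^1,\dots,s^k$, with constants $(\Lambda,\alpha)$, if it is $\omega(x,r)$-minimizing in every ball $B_r(x)$, where
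\begin{equation}\label{e:control}
\omega(x,r)=\Lambda\sum_{l:\ B^l\cap B_r(x)\neq\emptyset}\min\Big\{\frac r{s^l},\frac{s^l}r\Big\}^\alpha .
\end{equation}
This notion is invariant under translations and dilations.

\begin{proposition}\label{p:volumes}
Every solution of \eqref{e:iso} in $\R^4$ is controlled, with constants $(C(N),1)$, by at most $C(N)$ balls whose union contains its bounded chambers.
\end{proposition}

\begin{proof}
Let $\E$ be a solution and $s_h=m_h^{1/4}$. Rearranging the chambers inside a ball into parallel slabs gives, as in \cite{CS},
\begin{equation}\label{e:upper}
P(\E;B_r(x))\le Cr^3 .
\end{equation}

\emph{Step 1: $I$ is continuous on $[0,\infty)^N$, and $P(\E(h))\le Cs_h^3$.} In any cluster, the volume of a bounded chamber $E$ can be changed by $\pm t^4$ at a cost $Ct^3$. To add volume, use a distant ball. To remove it, choose by averaging a grid of cubes $Q$ of side $t$ with $\sum_Q\cH^3(E\cap\partial Q)\le8|E|/t$. Order the cubes meeting $E$ by increasing ratio $\cH^3(E\cap\partial Q)/|E\cap Q|$, and take them until they contain a volume $t^4$ of $E$. That volume is then at most $2t^4$, so the total cut is at most $16t^3$. Trim the last cube by a coordinate hyperplane, and give the selected part of $E$ to the exterior chamber.

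This proves continuity. Next, merging $\E(h)$ with the neighbor sharing its largest interface saves at least $P(\E(h))/N$, and restoring the volumes costs at most $Cs_h^3$. The bound follows. Applying the relative isoperimetric inequality in cubes of side $c s_h$, we also find a point $x_h$ with
\begin{equation}\label{e:conc}
|\E(h)\cap B_{s_h}(x_h)|\ge cs_h^4 .
\end{equation}

\emph{Step 2: pressures.} By the existence of volume-fixing variations \cite[Chapter 29]{Mag}, there is $p\in\R^N$ such that $I(m+v)\le I(m)+p\cdot v+o(|v|)$ and
\begin{equation}\label{e:press}
\int_{\partial\E}\Div_{\partial\E}X=\sum_{h\ge1}p_h\int_{\E(h)}\Div X\qquad\text{for }X\in C^1_c(\R^4;\R^4).
\end{equation}
We claim that $|p_h|s_h\le C$. Otherwise $q=\max_h|p_h|s_h\to\infty$ along a sequence of minimizers. We may assume that the maximum is attained at $h=1$, and that $s_1=1$ and $x_1=0$. Let $g=q^{-1}\sum_{h\ge1} p_h1_{\E(h)}$. By \eqref{e:upper} and \eqref{e:press}, $\nabla g\to0$ in distributions.

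Pass to a subsequence. The terms of $g$ with $s_h\to0$ have $L^1$ norm at most $s_h^3$, and those with $s_h\to\infty$ are bounded by $1/s_h$. The others converge in $L^1_{\rm loc}$ to multiples of the indicator functions of disjoint sets of finite volume. So the limit of $g$ is constant and integrable, hence zero. This contradicts \eqref{e:conc} and $|p_1|=q$.

In the variables $m_h^{3/4}$, the continuous function $I$ therefore has bounded upper Dini derivatives, so it is Lipschitz. In particular
\begin{equation}\label{e:lip}
I(m)\le I(m')+C\sum_{h\ge1}|m_h-m_h'|/s_h .
\end{equation}

\emph{Step 3: $\E$ is $\omega$-minimizing in $B=B_r(x)$, where $\omega=C\sum\min\{r/s_h,s_h/r\}$ and the sum runs over the bounded chambers meeting $B$.} Call a chamber meeting $B$ large if $h=0$ or $s_h\ge r$, and small otherwise. If none is large, one of them has $s_h\ge cr$, and the claim follows from \eqref{e:upper}. Otherwise let $\F$ be a competitor. Inside $B$, give all points whose label in $\F$ is not large to one large chamber, and then put back the small chambers of $\E$. The result agrees with $\E$ near $\partial B$. By Step 1 its perimeter exceeds that of $\F$ by at most $C\sum_{\rm small}s_h^3$. Its volumes differ from those of $\E$ only for large chambers, and by at most $|B|$. We conclude by \eqref{e:lip}.

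\emph{Step 4: $\E(h)$ is covered by at most $C$ balls of radius $s_h$.} Assume $s_1\le\dots\le s_N$ and argue by induction on $h$. The $s_h$-neighborhood of $\E(1)\cup\dots\cup\E(h-1)$ is covered by $C$ such balls. If $x\in\overline{\E(h)}$ lies outside this neighborhood, then $\E$ is $(C/s_h,1)$-minimizing in $B_{s_h}(x)$ by Step 3. Lemma~\ref{l:infil} gives $|\E(h)\cap B_{s_h}(x)|\ge cs_h^4$. So a $2s_h$-separated set of such points has at most $C$ elements, which proves the claim.

The balls of Step 4 control $\E$ by Step 3.
\end{proof}

\subsection{A \L ojasiewicz inequality}

Fix a minimizing cone $\bC$ and let $\Gamma=\partial\bC\cap\Sp^3$. If $\Gamma$ is empty, everything in this subsection is trivial. Otherwise $\Gamma$ is the union of the $C^{1,\beta}$ surfaces with corners $\Gamma_{ik}=S_{ik}\cap\Sp^3$. Each point of $\Gamma$ is the center of a $C^{1,\beta}$ chart $\chi:B_\rho\subset\R^3\to\Sp^3$ which maps a plane, $\bY\times\R$ or $\bT$ to $\Gamma$, and such that $D\chi(0)$ is an isometry.

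A \emph{compatible function} is a family $f=(f_{ik})$ of functions on the $\Gamma_{ik}$ such that $f_{ki}=-f_{ik}$ and $f_{ik}+f_{kl}+f_{li}=0$ on triple curves. The model is $f_{ik}=X\cdot\nu_{ik}$, for a continuous field $X$. The spaces $\Lip$ and $H^1$ below consist of compatible functions. Our first task is to reconstruct $X$ from $f$ without losing regularity.

On $\bT$, cut the six faces along their bisectors and identify the twelve resulting sectors with a single one. A compatible function becomes a map into $\R^{12}$, with values in a subspace $V_1$ on one side of the sector and in a subspace $V_2$ on the other. Likewise, a continuous vector field becomes a map into $(\R^3)^{12}$, with boundary values in subspaces $W_1,W_2$. Taking normal components maps $(\R^3)^{12}$, $W_1$, $W_2$, $W_1\cap W_2$ \emph{onto} $\R^{12}$, $V_1$, $V_2$, $V_1\cap V_2$. For the last pair, note that compatible constants have the form $a_k-a_i$, and so are the normal components of one vector. Lifting a basis adapted to $V_1$ and $V_2$, we get a linear right inverse which sends $V_1$ into $W_1$ and $V_2$ into $W_2$. Applied pointwise, it turns compatible functions into continuous vector fields. The same construction works without cuts on $\bY\times\R$, where there is one subspace, and on a plane. In a chart $\chi$ we apply it to $f\circ\chi$ and multiply the result by the constant matrix $D\chi(0)$. This gives an operator $T_\chi$.

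Fix disjoint charts at the vertices, and call \emph{slits} the images of the inner halves of their bisectors. Fix $0<\kappa<\min\{\beta,1/2\}$. A function is \emph{piecewise $C^\kappa$} if it is $\kappa$-H\"older for the path distance on the faces cut along the slits. We denote the norm by $\|\cdot\|_\kappa$.

Given $\eta>0$, cover $\Gamma$ by charts on which $|D\chi-D\chi(0)|\le\eta$. We first take restrictions of the vertex charts, then much smaller charts along the triple curves which avoid the slits, and finally charts inside the faces. The overlap can be bounded independently of $\eta$. Take a subordinate smooth partition of unity $\zeta_\chi$, in which only one term is nonzero near each vertex, and set $Tf=\sum\zeta_\chi T_\chi f$. Then
\begin{equation}\label{e:T}
\nu\cdot Tf=f+R_0f,\qquad \nu\cdot d(Tf)=df+R_1\,df+R_2f,\qquad d(Tf)=R_3\,df+R_4f .
\end{equation}
Each $R_a$ is a finite sum of compositions with $C^{1,\beta}$ maps, multiplied by piecewise $C^\beta$ coefficients. On $L^2$ and $L^\infty$ the operators $R_0,R_1$ have norm at most $C\eta$, and $T,R_3$ have norm at most $C$, with $C$ independent of $\eta$. Similarly,
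\begin{equation}\label{e:TH}
\|R_1F\|_\kappa\le C\eta\|F\|_\kappa+C_\eta\|F\|_\infty,\qquad \|R_3F\|_\kappa\le C\|F\|_\kappa+C_\eta\|F\|_\infty,
\end{equation}
and the same holds for the transposed operators. For $f$ small in $\Lip$ define
\[
\Psi_f(x)=\frac{x+Tf(x)}{|x+Tf(x)|},\qquad \cA(f)=\cH^2(\Psi_f(\Gamma))=\int_\Gamma J(x,Tf,d(Tf)).
\]
The integrand is analytic in its last two variables, and $D\cA(0)=0$ because $\bC$ is stationary.

\begin{lemma}\label{l:reduction}
If $\eta$ is small, there are a finite dimensional space $\cN\subset\Lip$, with $L^2$ projection $\Pi$, and an analytic map $\Upsilon$ from a neighborhood of $0\in\cN$ to $\Lip$, such that $\Upsilon(0)=0$ and $\Pi\Upsilon(\xi)=\xi$. Moreover, whenever $\Pi w=0$ and $f$ is small in $\Lip$,
\begin{equation}\label{e:red}
D\cA(\Upsilon(\xi))[w]=0,\qquad D^2\cA(f)[w,w]\ge c\|w\|_{H^1}^2 .
\end{equation}
\end{lemma}

\begin{proof}
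Let $\cX$ be the space of $f\in\Lip$ with $df$ piecewise $C^\kappa$. Let $\cX_0$ be the subspace where, at each vertex $v$, the twelve limits $df(v)$ are those of the normal component of an infinitesimal rotation of $\bT$. Let $\cY'$ be the space of functionals
\[
g\mapsto\int_\Gamma F\cdot dg+hg,\qquad F\text{ piecewise }C^\kappa,\quad h\in L^\infty,
\]
with the quotient norm. Call $F$ \emph{balanced} if, at each vertex $v$, $\int_{\bT}F(v)\cdot dG=0$ for all compatible $G$ on $\bT$ with compact support. The functionals with balanced $F$ form a subspace $\cY$. It has finite codimension and is the continuous image of a Banach space, so it is closed. Subtracting a cutoff of $F(v)$ in the chart and changing $h$, we can represent every element of $\cY$ with $F$ vanishing at the vertices. None of these spaces depends on $\eta$.

\emph{Step 1: $L_0f[g]=\int_\Gamma df\cdot dg+fg$ defines an isomorphism $L_0:\cX_0\to\cY$.}

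We begin with the compatible harmonic functions $r^\lambda\varphi$ on $\bT$, compare \cite{CES}. The link of $\bT$ is the complete graph on four nodes, with arcs of length $\vartheta=\arccos(-1/3)$. On each arc $\varphi''=-\lambda^2\varphi$. At a node, orient the arcs outwards and their normals counterclockwise. Then the values of $\varphi$ add up to zero and those of $\varphi'$ agree. So $\psi=\varphi'$ is a continuous function on the graph, and its outward derivatives add up to zero at each node. If $0<\lambda\vartheta<\pi$, then $\psi$ is determined by its values at the nodes, and these form an eigenvector of the adjacency matrix with eigenvalue $3\cos(\lambda\vartheta)$. The eigenvalues are $3$ and $-1$, the latter of multiplicity three. Hence the only homogeneous solutions of degree less than $\pi/\vartheta$ are the constants and the three rotations. Note that $\pi/\vartheta>3/2$. Gradients of rotations are balanced, so $L_0$ maps $\cX_0$ into $\cY$.

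Given an element of $\cY$, the Lax--Milgram theorem provides a unique solution $f\in H^1$, and $f\in L^p$ for all $p<\infty$. In the chart at a vertex, let
\[
\Phi(r)=\min_\ell\Big(r^{-2}\int_{\bT\cap B_r}|df-d\ell|^2\Big)^{1/2},
\]
where $\ell$ ranges over rotations, and let $\ell_r$ attain the minimum. Compare $f$ with the compatible harmonic function having the same trace on $\partial B_r$, and expand the latter in homogeneous solutions. The metric is Euclidean up to $O(r^\beta)$ and $F=O(r^\kappa)$. We obtain, for $\tau\in(0,1)$,
\[
\Phi(\tau r)\le C\tau^{1/2}\Phi(r)+C_\tau r^\kappa\big(1+|d\ell_r|+\Phi(r)\big),\qquad |d\ell_{\tau r}-d\ell_r|\le C_\tau\Phi(r).
\]
Campanato's iteration gives $\Phi(r)\le Cr^\kappa$, and a rotation $\ell_0$ with $|d\ell_r-d\ell_0|\le Cr^\kappa$.

Along a triple curve or a slit, fold the adjacent sheets onto a half-disc. At the tip of a slit we first prolong it. Once the coefficients are frozen, the equation splits into scalar Dirichlet and Neumann problems for the Laplacian, so the usual $C^{1,\kappa}$ estimates hold. Applying them to $f-\ell_0$ on dyadic annuli around each vertex, we get $f\in\cX_0$.

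\emph{Step 2: the second variation.} Let $L=D^2\cA(0)$, $X=Tf$ and $Y=Tg$. Expanding the Jacobian, and orienting the faces by their normals, we find
\[
Lf[g]=\int_\Gamma(\nu\cdot dX)\cdot(\nu\cdot dY)+\sum_{i<k}\int_{\Gamma_{ik}}\det(x,\nu_{ik},dX\wedge dY)+\dots,
\]
where the dots are terms with $C^\beta$ coefficients and at most one derivative. Choose smooth fields $q_i$ which are $\eta$-close to $\nabla u_i^{\bC}$ in $C^\kappa(\Sp^3)$. By \eqref{e:normal}, $\nu_{ik}$ is $2\eta$-close to $q_k-q_i$. With $q_k-q_i$ in place of $\nu_{ik}$, the sum becomes a sum of integrals of $\det(x,q_i,dX\wedge dY)$ over the closed Lipschitz surfaces $\partial\bC(i)\cap\Sp^3$. Stokes' theorem removes the derivative from $Y$. So \eqref{e:T} and \eqref{e:TH} give
\begin{align}
\|(L-L_0)f\|_{\cY'}&\le C\eta\|f\|_{\cX}+C_\eta\|f\|_{\Lip},\label{e:pert}\\
Lf[f]&\ge(1-C\eta)\|df\|_{L^2}^2-C_\eta\|f\|_{H^1}\|f\|_{L^2}.\label{e:garding}
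\end{align}
Fix $\eta$ small. Let $\cN$ be spanned by sufficiently many of the first eigenfunctions of $L_0$. They lie in $\cX_0$, by the argument of Step 1. Then \eqref{e:garding} gives the inequality in \eqref{e:red} for $f=0$. It persists for small $f$, because $|(D^2\cA(f)-L)[w,w]|\le C\|f\|_{\Lip}\|w\|^2_{H^1}$.

\emph{Step 3: the angle conditions at the vertices.} The map $D\cA:\cX\to\cY'$ is analytic near $0$, but it need not take values in $\cY$. Let $\cZ$ be the set of small $f\in\cX$ for which the tangent cone of $\Psi_f(\Gamma)$ at each vertex is congruent to $\bT$. For $f\in\cZ$, the expression $\int_{\bT}F(v)\cdot dG$ associated with $D\cA(f)$ is a first variation of this cone, so it vanishes. Thus $D\cA(\cZ)\subset\cY$.

We claim that $\cZ$ is an analytic submanifold with $T_0\cZ=\cX_0$. Transport the tangent cone at $\Psi_f(v)$ parallelly to $v$. Record its four edge directions, and the six determinants formed by the image of a bisector with the two adjacent edges. This defines an analytic map of $f$ into $(\Sp^2)^4\times\R^6$, whose differential at $0$ depends only on $df(v)$. The admissible values of $df(v)$ are given by three slopes with zero sum along each edge, and by one slope along each bisector. The former move the edge directions freely, and the latter then change the determinants freely. So the differential is an isomorphism on this space of dimension $14$. The cone is congruent to $\bT$ exactly when the determinants vanish and the four directions lie in the $SO(3)$-orbit of the initial ones. The claim follows.

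\emph{Step 4: conclusion.} By Step 3, $L$ maps $\cX_0$ to $\cY$. By Step 1 and \eqref{e:pert}, the operators $L_s=L_0+s(L-L_0)$, for $s\in[0,1]$, satisfy $\|f\|_{\cX}\le C\|L_sf\|_{\cY'}+C\|f\|_{\Lip}$ on $\cX_0$. Since $\cX$ embeds compactly in $\Lip$, they are semi-Fredholm. Hence $L:\cX_0\to\cY$ is Fredholm of index zero. The analytic map
\[
\cZ\times\cN\to\cY\times\cN,\qquad (f,z)\mapsto\big(D\cA(f)-\langle z,\cdot\rangle_{L^2},\ \Pi f\big)
\]
therefore has a differential of index zero at the origin. This differential is injective: if $Lf=\langle z,\cdot\rangle$ and $\Pi f=0$, then $Lf[f]=0$, so $f=0$ and $z=0$. By the inverse function theorem we can define $\Upsilon(\xi)$ as the first component of the preimage of $(0,\xi)$.
\end{proof}

\begin{proposition}\label{p:loj}
For each minimizing cone $\bC$ there are $\eps_0,C>0$ and $\gamma\in(0,\frac12]$ with the following property. If $\E$ is $\eps_0$-close to $\bC$ at scale $1$ and is $\omega$-minimizing in $B_{e^3}$, with $\omega\le1$, then
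\[
|P(\E;A_1)-P(\bC;A_1)|^{2-2\gamma}\le C\Big(\int_{\partial\E\cap A}|x\cdot\nu|^2+\sqrt\omega\Big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: $\partial\E$ is a graph.} Let $u$ be the defining map. For $|t|\le2$ and $y$ near $\Sp^3$ set $U(t,y)=e^{-t}|y|\,u(e^ty/|y|)$, which is $C^1$-close to $u^{\bC}(y)$. For a time dependent compatible function $f$, put
\[
G(f)_{ik}(t,x)=(U_k-U_i)\big(t,x+Tf(t,x)\big).
\]
This is again compatible. Choose $\eps_0\ll\eps_1\ll\eps_2\ll1$. By \eqref{e:normal} and \eqref{e:T}, the map $f\mapsto f-G(f)$ preserves the set $\{|f|\le\eps_1,\ |df|\le\eps_2,\ |\partial_tf|\le\eps_2\}$, and contracts it in the uniform norm. Let $f$ be the fixed point.

The map $\Psi_{f(t)}$ is close to the identity in the Lipschitz norm. It sends each vertex, edge and face of $\Gamma$ into the set where the corresponding components of $U(t,\cdot)$ coincide. Arguing by degree, first for edges and then for faces, it maps each of them onto the corresponding piece of $e^{-t}\partial\E\cap\Sp^3$. So $(t,x)\mapsto e^t\Psi_{f(t)}(x)$ parametrizes $\partial\E$.

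Its area element is $e^{3t}J\sqrt{1+V^2}$, where $V$ is the normal velocity of $\Psi_{f(t)}(\Gamma)$, and $|x\cdot\nu|^2/|x|^2=V^2/(1+V^2)$. By \eqref{e:T}, the $L^2$ norms of $V$ and $\partial_tf$ are comparable. Let $\|\cdot\|$ be the norm of $L^2((-2,2)\times\Gamma)$, and set
\[
\|g\|_1=\|g\|+\|dg\|,\qquad S^2=\|\partial_tf\|^2+\sqrt\omega .
\]
Then $S^2$ is bounded by the right-hand side in the statement, and
\begin{equation}\label{e:area}
P(\E;A_1)-P(\bC;A_1)=\int_{-1}^0e^{3t}\big(\cA(f(t))-\cA(0)\big)\,dt+O(S^2).
\end{equation}

\emph{Step 2: first variation.} Let $g(t,x)$ be compatible, compactly supported in $|t|<2$, and with Lipschitz norm at most $C$. For small $s$, the graph of $f+sg$ is the image of that of $f$ under a bi-Lipschitz homeomorphism supported in $A$. So it bounds a competitor for $\E$. Its area has bounded second derivative in $s$. By almost minimality, the first derivative at $s=0$ is $O(\sqrt\omega)$. Separating the terms which contain $V$, we get
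\begin{equation}\label{e:first}
\Big|\int e^{3t}D\cA(f(t))[g(t)]\,dt\Big|\le C\|\partial_tf\|\big(\|g\|_1+\|\partial_tg\|\big)+C\sqrt\omega .
\end{equation}

\emph{Step 3: reduction.} Let $\xi(t)=\Pi f(t)$, $w=f-\Upsilon(\xi)$ and $a=\cA\circ\Upsilon$. Then $\Pi w=0$, $\|\partial_tw\|\le CS$, and the oscillation of $\xi$ is at most $CS$. Let $\phi(t)$ be a cutoff function in $(-2,2)$, equal to $1$ on $[-1,0]$. By \eqref{e:red} we have $D\cA(f)[w]\ge c\|w\|_{H^1}^2$. So \eqref{e:first} with $g=\phi^2w$ gives $\|\phi w\|_1\le CS$.

For a unit vector $z\in\cN$ we have $\Pi(D\Upsilon(\xi)z-z)=0$. Hence, again by \eqref{e:red},
\[
D\cA(f)[z]=Da(\xi)[z]+O(\|w\|_{H^1}),\qquad \cA(f)=a(\xi)+O(\|w\|_{H^1}^2).
\]
Using \eqref{e:first} with $g=\phi^2z$, and the bound on the oscillation of $\xi$, we find $|Da(\xi(t))|\le CS$ for all $t$. The classical \L ojasiewicz inequality for the analytic function $a$ gives $|a(\xi(t))-a(0)|^{1-\gamma}\le CS$. So the right-hand side of \eqref{e:area} is $O(S^{1/(1-\gamma)})$.
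\end{proof}

\begin{corollary}\label{c:densities}
For given $N$, the densities of minimizing cones in $\R^4$ form a finite set.
\end{corollary}

\begin{proof}
These cones form a compact set. By Propositions~\ref{p:smooth} and \ref{p:loj}, with $\omega=0$ and $x\cdot\nu=0$, the density is locally constant on it.
\end{proof}

\subsection{Necks}

The next proposition says that the cone does not drift along an annulus where the density ratio is almost constant, however long the annulus is. The summation is a discrete version of Simon's argument, as in \cite{CM}.

\begin{proposition}\label{p:neck}
Let $\bC$ be a minimizing cone of density $\theta$, and let $\eps>0$. There are $\delta>0$ and $L>e^4$ with the following property. Let $0\le a<b/L^2$, and let $\E$ be a partition of $B_b$ such that:
\begin{itemize}
\item[(i)] for $r\in(a,b)$, $\E$ is $\omega(r)$-minimizing in $B_r$, where $\omega(r)=\delta\big((r/b)^\alpha+(a/r)^\alpha\big)$;
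\item[(ii)] $\E$ is $(\delta b^{-\alpha},\alpha)$-minimizing in $B_b\setminus\overline B_a$;
\item[(iii)] $|M(\E,0,r)-\theta|\le\delta$ for $r\in(a,b)$;
\item[(iv)] $d(L\E/b,\bC;A_1)\le\delta$.
\end{itemize}
Then $\E$ is $\eps$-close to $\bC$ at every scale $r\in(La,b/L]$.
\end{proposition}

\begin{proof}
We may assume $\eps\le\eps_0$. There are $\eta>0$ and $L$ such that, for all small $\delta$ and $r\in(La,b/L]$,
\begin{equation}\label{e:upgrade}
d(\E/r,\bC;A_1)\le\eta\quad\Longrightarrow\quad\E\text{ is $\eps$-close to $\bC$ at all scales in }[r/e,r].
\end{equation}
Indeed, if $\eta,\delta\to0$ and $L\to\infty$, the partitions $\E/r$ subconverge to a minimizer with $M\equiv\theta$. By \eqref{e:mono} it is a cone, so it is $\bC$. The convergence is smooth away from $0$, by (ii) and Proposition~\ref{p:smooth}, and Lemma~\ref{l:maps}(c) applies.

Set $r_k=e^{-k}b/L$ and
\[
g_k=M(\E,0,r_k)-\theta+\frac{8\sqrt\delta}\alpha\Big((r_k/b)^{\alpha/2}-(a/r_k)^{\alpha/2}\Big),\qquad \Delta_k=g_{k-3}-g_{k+3}.
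\]
Then $|g_k|\le C\sqrt\delta$. By \eqref{e:mono} the sequence $g_k$ is nonincreasing, and
\begin{equation}\label{e:Delta}
\int_{\partial(\E/r_k)\cap A}|x\cdot\nu|^2+\sqrt{\omega(r_k)}\le C\Delta_k .
\end{equation}
Suppose that $r_m>La$, and that $\E$ is $\eps$-close to $\bC$ at the scales $r_0,\dots,r_m$. We have $P(\E/r_k;A_1)=M(\E,0,r_k)-e^{-3}M(\E,0,r_{k+1})$, and so
\[
P(\E/r_k;A_1)-P(\bC;A_1)=(1-e^{-3})g_k+O(\Delta_k).
\]
Proposition~\ref{p:loj} and \eqref{e:Delta} give $|g_k|^{1-\gamma}\le C\sqrt{\Delta_k}$ for $k\le m$. The same bound holds for $g_{k\pm3}$, since $|g_{k\pm3}-g_k|\le\Delta_k$. With $\psi(s)={\rm sign}(s)|s|^\gamma$ it follows that
\[
\sqrt{\Delta_k}\le C\big(\psi(g_{k-3})-\psi(g_{k+3})\big),\qquad\text{and so}\qquad\sum_{k=0}^m\sqrt{\Delta_k}\le C\delta^{\gamma/2}.
\]
The radial derivative of the indicator function of a chamber is bounded by the measure $|x\cdot\nu|\,|x|^{-1}\cH^3$ on $\partial\E$. So \eqref{e:Delta} gives $d(\E/r_k,\E/r_{k+1};A_1)\le C\sqrt{\Delta_k}$. Therefore
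\[
d(\E/r_m,\bC;A_1)\le\delta+C\delta^{\gamma/2}\le\eta
\]
if $\delta$ is small, independently of $m$. By \eqref{e:upgrade}, closeness extends to $[r_{m+1},r_m]$. The induction starts by (iv) and \eqref{e:upgrade}.
\end{proof}

For $\eps$ small in terms of $\bC$, such a neck can be \emph{straightened}. Put $a'=La$ and $b'=b/L$, and assume $b'>100a'$. By Lemma~\ref{l:maps}(a), $\E$ is defined in $\{a'<|x|<b'\}$ by a map $u$ with
\[
|x|^{-1}|u-u^{\bC}|+|\nabla u-\nabla u^{\bC}|\le C\eps .
\]
Let $\zeta$ be a radial cutoff function, equal to $1$ on $\{4a'<|x|<b'/4\}$ and supported in $\{2a'\le|x|\le b'/2\}$, whose two transitions are dilations of fixed ones. Split $\zeta(u^{\bC}-u)$ by a dyadic partition of unity. Apply Lemma~\ref{l:maps}(b), rescaled, first to all the even terms and then to all the odd ones. We obtain a bi-Lipschitz homeomorphism, supported in the neck, which maps $\E$ to $\cP(u+\zeta(u^{\bC}-u))$. This partition equals $\bC$ in $\{4a'<|x|<b'/4\}$. The homeomorphism is a $C^1$ diffeomorphism, except possibly at the origin when $a=0$.

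\subsection{Finiteness}

In this subsection, a \emph{deformation} is a compactly supported bi-Lipschitz homeomorphism which is a $C^1$ diffeomorphism outside a finite set. A sequence of partitions is \emph{settled} in an open set if it converges smoothly outside a finite set, and is independent of $j$ in a neighborhood of that finite set.

Let $\E_j$ be partitions of $\R^4$, controlled by a fixed number of marked balls with fixed constants. We pass to subsequences freely. Thus $\E_j\to\E$ in $L^1_{\rm loc}$, and each sequence of marked balls either has radii bounded below, or leaves every compact set, or \emph{collapses} to a point. By \eqref{e:control}, $\E$ is $(\Lambda',\alpha)$-minimizing for some $\Lambda'$.

Call $p$ \emph{bad} if $p\in\Sigma^0(\partial\E)$ or if some marked ball collapses to $p$. Bad points form a locally finite set. Away from it the convergence is smooth, by Proposition~\ref{p:smooth}. The \emph{complexity} of $p$ is the pair $(k,\theta)$, where $k$ is the number of marked balls collapsing to $p$ and $\theta$ is the density of $\E$ at $p$. We order complexities lexicographically. By Corollary~\ref{c:densities}, we can argue by induction on them.

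\begin{lemma}\label{l:settle}
Let $U$ be a ball centered at a bad point $p$, whose closure contains no other bad point. Along a subsequence there are deformations $\Phi_j$, supported in $U$, such that $\Phi_j(\E_j)$ is settled in $U$.
\end{lemma}

\begin{proof}
Let $(k,\theta)$ be the complexity of $p$, and assume the lemma for all smaller complexities and all sequences. Fix a tangent cone $\bC$ of $\E$ at $p$, and $\theta'<\theta$ such that no minimizing cone has density in $[\theta',\theta)$. Write $M_j(x,r)=M(\E_j,x,r)$.

\emph{Step 1: centers and scales.} We choose $x_j\to p$ and $t_j\to0$. When $t_j>0$ we denote by $\G$ a limit of $\G_j=(\E_j-x_j)/t_j$, and we check that all bad points of this sequence have smaller complexity.

Suppose first that $k\ge1$. Let $x_j$ be the center of one of the balls collapsing to $p$, and let $B_{s_j}(x_j)$ be the smallest ball with this center containing all of them. Fix $b_0$ with $\inf_{t\le b_0}M(\E,p,t)>\theta'$. Let $t_j$ be the largest $t\in[s_j,b_0]$ with $M_j(x_j,t)\le\theta'$, or $t_j=s_j$ if there is none. By lower semicontinuity of the perimeter, $t_j\to0$.

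If $t_j/s_j$ is bounded, fewer than $k$ marked balls of $\G_j$ collapse to any one point. If $t_j/s_j\to\infty$, they all collapse to the origin. In that case $\G$ is minimizing and $M(\G,0,1)\le\theta'$, so its density at the origin is less than $\theta$. In both cases the complexity has decreased.

Suppose now that $k=0$. Then the $\E_j$ are uniformly $(\Lambda',\alpha)$-minimizing near $p$, and $p\in\Sigma^0(\partial\E)$. For small $b_0$, $p$ is the only point of $\overline B_{b_0}(p)$ with density at least $\theta'$. Otherwise some tangent cone at $p$ would have density at least $\theta$ at a point other than its vertex, and would split off a line. Let
\[
\tau_j=\inf\{t>0:\ M_j(x,t)\ge\theta'\text{ for some }x\in\overline B_{b_0}(p)\}.
\]
Then $\tau_j\to0$. If $\tau_j>0$, choose $t_j\in[\tau_j,2\tau_j)$ and $x_j\in\overline B_{b_0}(p)$ with $M_j(x_j,t_j)\ge\theta'$. If $\tau_j=0$, then by \eqref{e:mono} there is $x_j\in\overline B_{b_0}(p)$ where $\E_j$ has density at least $\theta'$, hence at least $\theta$, and we set $t_j=0$. By \eqref{e:mono}, $\E$ has density at least $\theta'$ at any limit of the $x_j$. So $x_j\to p$. When $t_j>0$, we have $M(\G,y,t)\le\theta'$ for all $y$ and all $t<1/2$. Again the complexity has decreased.

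\emph{Step 2: the neck.} For small $b$ and large $j$, formula \eqref{e:control} shows that $\E_j$ is $C(r^\alpha+(t_j/r)^\alpha)$-minimizing in $B_r(x_j)$ for $t_j<r<2b$. It also shows that $\E_j$ is $(C,\alpha)$-minimizing in $B_b(x_j)\setminus\overline B_{t_j}(x_j)$. Here $C$ does not depend on $b$ or $j$. By \eqref{e:mono}, for $R>1$ and $Rt_j<r<b$,
\begin{equation}\label{e:above}
M_j(x_j,r)\le\theta+o_b(1)+CR^{-\alpha}+o_j(1),
\end{equation}
where $o_b(1)\to0$ as $b\to0$, and $o_j(1)\to0$ as $j\to\infty$ for fixed $b$.

If $t_j>0$, then $\G$ is $Cr^{-\alpha}$-minimizing in $B_r$ for $r>1$, and minimizing in every ball disjoint from $B_1$. Its blow-downs are therefore minimizing cones, and by Proposition~\ref{p:smooth} the sequence $\G_j$ has finitely many bad points. The density of the blow-downs is $\lim_{r\to\infty}M(\G,0,r)$. It is at most $\theta$ by \eqref{e:above}, and at least $\theta'$ by the choice of $t_j$. So it equals $\theta$. By \eqref{e:mono}, $M_j(x_j,r)$ is then almost at least $\theta$ for $Rt_j<r<b$, provided $b$ is small and $R$ and $j$ are large. The same is true when $t_j=0$, since the density at $x_j$ is at least $\theta$.

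Fix $\eps$ small in terms of $\bC$, and take $\delta,L$ from Proposition~\ref{p:neck}. Choose $b$ small, with $B_{2b}(p)\subset U$ and $d(L(\E-p)/b,\bC;A_1)<\delta$. Then choose $R$ large. For large $j$, Proposition~\ref{p:neck} applies to $\E_j-x_j$, with $a=Rt_j$.

\emph{Step 3: the deformation.} Straighten this neck. Near its outer end $\E_j-x_j$ converges smoothly, and near its inner end $\G_j$ does. By Lemma~\ref{l:maps}(c), at the cost of replacing $\eps$ by $C\eps$, we can choose the defining maps so that they converge in $C^1$ on the two transition annuli, after rescaling the inner one by $t_j$. The straightened partitions then converge smoothly on these annuli. If $t_j=0$, they equal $x_j+\bC$ in $B_{b'/4}(x_j)$.

If $t_j>0$, we may assume that the bad points of $\G_j$ lie in $B_R$. Apply the inductive hypothesis in small disjoint balls around them. After this, and after the straightening, $\G_j$ is settled in $B_{8LR}$. Now apply a radial diffeomorphism centered at $x_j$, which maps $B_{8a'}(x_j)$ onto $B_{b'/10}(x_j)$ by a dilation and is the identity outside $B_{b'/5}(x_j)$. It preserves $x_j+\bC$. So the new partition equals $x_j+\bC$ where $b'/20<|x-x_j|<b'/4$. In $B_{b'/10}(x_j)$ it is a dilation of the settled sequence, by a factor independent of $j$.

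In both cases we finally apply diffeomorphisms supported in $U$, which tend to the identity in $C^1$ and translate $B_b(x_j)$ to $B_b(p)$. The resulting sequence is settled in $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
It suffices to show that every sequence of solutions $\E_j$ has a subsequence whose terms are all equivalent, and along which $\cH^0(\Sigma^0(\partial\E_j))$ is bounded. By Proposition~\ref{p:volumes} the $\E_j$ are uniformly controlled. After dilations, all marked balls lie in $B_1$, and so do all bounded chambers. There are then finitely many bad points. Applying Lemma~\ref{l:settle} at each of them, we get deformations $\Phi_j$ such that $\Phi_j(\E_j)$ is settled in $\R^4$.

Let $Z$ be the corresponding finite set. By Lemma~\ref{l:maps}(a), in $\R^4\setminus Z$ the partitions $\Phi_j(\E_j)$ are defined by maps $u^j\to u$, which we can take equal to $u$ near $Z$ and near infinity. By Lemma~\ref{l:maps}(b), for large $j$ they are all mapped to their limit by $C^1$ diffeomorphisms.

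By construction, $\Phi_j$ is a $C^1$ diffeomorphism outside $\Phi_j^{-1}(Z)$. So outside this set $\E_j$ is defined by a regular map, and its tangent cones split off a line. Hence $\cH^0(\Sigma^0(\partial\E_j))\le\cH^0(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:threshold}(i)]
Let $\bC$ be a tangent cone at a point. For every $\eps>0$, Proposition~\ref{p:neck} applies with $a=0$ and a suitable small $b$. So $\bC$ is the only tangent cone, and the straightening is the required local homeomorphism. A $(\Lambda,\alpha)$-minimizing cluster contained in $B_R$ has perimeter at most $C(\Lambda,R)$. It is therefore controlled by the single marked ball $B_R$, and the preceding proof applies.
\end{proof}

\subsection{The topology of the cones}

\begin{proof}[Proof of Theorem~\ref{t:cones}]
Let $\Gamma=\partial\bC\cap\Sp^3$. Here a face $F$ is a component of some $\Gamma_{ik}$. The faces are minimal surfaces in $\Sp^3$, and they are smooth up to the triple curves away from the vertices \cite{KNS}. At distance $r$ from a vertex, the second fundamental form $\mathrm{II}$ is $O(r^{\beta-1})$, by \cite[Section 4.5]{MN}. So it is square integrable on the faces and integrable on the triple curves.

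Let $n_F$ be the number of corners of $F$, and set
\[
W_F=\frac12\int_F|\mathrm{II}|^2,\qquad c_F=2\pi\chi(F)-n_F\arccos\tfrac13 .
\]
The Gauss curvature of $F$ is $1-\frac12|\mathrm{II}|^2$, and the exterior angle at a corner is $\arccos\frac13$. The Gauss--Bonnet formula gives
\begin{equation}\label{e:GB}
\int_{\partial F}k_g=c_F-|F|+W_F .
\end{equation}
Along a triple curve the three conormals add up to zero, and hence so do the three geodesic curvatures. With $R=\sum c_F$ and $W=\sum W_F$, we obtain
\begin{equation}\label{e:total}
|\Gamma|=R+W .
\end{equation}

Let $f$ be a smooth compatible function vanishing near the vertices, and let $\phi\in C_c^\infty(0,\infty)$. The second variation of $\bC$ with normal velocity $\phi(|x|)f(x/|x|)$ is (see \cite{HMRR,GW})
\[
\int_0^\infty\phi'^2r^2\,dr\int_\Gamma f^2+\int_0^\infty\phi^2\,dr\ \sum_F\Big(\int_F\big(|df|^2-|\mathrm{II}|^2f^2\big)+\int_{\partial F}k_gf^2\Big),
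\]
and it is nonnegative. The infimum of $\int\phi'^2r^2/\int\phi^2$ is $1/4$. Using logarithmic cutoffs at the vertices, we can take $f$ equal to a constant $f_F$ on each face. By \eqref{e:GB},
\begin{equation}\label{e:stab}
\sum_Ff_F^2\Big(c_F-\frac34|F|-W_F\Big)\ge0 .
\end{equation}

Let $D$ be a cell. By the local models, $\overline D$ is a manifold with locally flat boundary. This boundary is connected, by Frankel's argument. Indeed, otherwise take a shortest path in $\overline D$ between two distinct boundary components. It is a geodesic. Each endpoint is touched by a ball contained in $D$, so it is an interior point of a face, because the dihedral angles are $2\pi/3$. The faces are minimal and $\Sp^3$ has positive Ricci curvature, so the second variation of length gives a contradiction.

Let $v_D$ be the number of vertices on $\partial D$. Three faces of $D$ and three edges meet at each of them. Hence $\sum_{F\subset\partial D}\chi(F)=\chi(\partial D)+v_D/2$ and $\sum_{F\subset\partial D}n_F=3v_D$, which gives
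\[
\sum_{F\subset\partial D}c_F=2\pi\chi(\partial D)-\sigma v_D .
\]
The function equal to $1$ on $\partial D$, with respect to the outer normal, and to $0$ elsewhere is compatible. So \eqref{e:stab} yields
\begin{equation}\label{e:cell}
2\pi\chi(\partial D)-\sigma v_D\ \ge\ \sum_{F\subset\partial D}\Big(\frac34|F|+W_F\Big)>0 .
\end{equation}
Thus $\partial D$ is a sphere, and $\overline D$ is a ball by the Schoenflies theorem \cite{Bro}. Since $\sigma=0.551285\ldots$, we have $v_D<4\pi/\sigma<23$.

Each face belongs to two cells and each vertex to four. Summing over the cells, we get $R=2\pi c-2\sigma v=4\pi\Theta_\flat$. Summing \eqref{e:cell} and using \eqref{e:total}, we get $R\ge\frac34(R+W)+W$, that is $W\le R/7$. Since $\Theta_{\bC}(0)=|\Gamma|/4\pi=(R+W)/4\pi$, this proves the density bounds and the equality case.

Finally, filling $B_1$ with a single chamber shows that $|\Gamma|/3\le2\pi^2$. Therefore
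\[
\frac c2\,(4\pi-22\sigma)\le R\le|\Gamma|\le6\pi^2 .
\]
As $4\pi-22\sigma>0.438$ and $12\pi^2<118.44$, we conclude that $c\le270$.
\end{proof}

\subsection{Dimension five}\label{s:five}

Write the points of $\R^5$ as $(x,y)\in\R^4\times\R$, and use the eight labels $\pm1,\dots,\pm4$. For $\eps\ge0$ let $\bK^\eps=\cP(u)$, where
\[
u_{\pm1}=\pm x_1+\eps,\qquad u_{\pm i}=\pm x_i\quad(i=2,3,4).
\]
The partition $\bK=\bK^0$ is the product of the hypercube cone with a line. It is minimizing, by Brakke's theorem \cite{Bra} and slicing. We say that a partition has a \emph{wall} in an open set if, for some $i$, the reduced boundaries of the chambers $i$ and $-i$ have a common part of positive area there. The cone $\bK$ has no walls. For $\eps>0$, $\bK^\eps$ has a wall in every ball centered on the $y$-axis.

\begin{lemma}\label{l:bump}
Let $\alpha\in(0,1)$ and $\lambda>0$. There is a partition $\E$ of $\R^5$ which equals $\bK$ outside $B_4$, has a wall in $B_2$, is $(C\lambda,\alpha)$-minimizing in $B_5$, and satisfies $P(\E;B_5)\le P(\bK;B_5)+\lambda$.
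\end{lemma}

\begin{proof}
Let $q=(4+\alpha)/5<1$. For a partition $\E$ and $j\ge0$ set
\[
m_j=d(\E,\bK^\eps;B_{1+2^{-j}}),\qquad \tilde m_j=d(\E,\bK;\R^5\setminus B_{4-2^{-j}}),\qquad Q(\E)=\lambda\sum_{j\ge0}2^{-j}(m_j^q+\tilde m_j^q).
\]
Let $\E$ minimize $P(\cdot\,;B_6)+Q$ among the partitions equal to $\bK$ outside $B_5$. A change in a ball of radius $r$ alters $Q$ by at most $C\lambda r^{4+\alpha}$, so $\E$ is $(C\lambda,\alpha)$-minimizing in $B_5$. Since $\bK$ is minimizing, both $Q(\E)$ and $P(\E;B_6)-P(\bK;B_6)$ are at most $Q(\bK)\le C\lambda\eps^q$. In particular $m_0$ and $\tilde m_0$ tend to $0$ with $\eps$.

For $t\in(4-2^{-j},4-2^{-j-1})$, let $\tilde h(t)$ be the area of the part of $\partial B_t$ where $\E$ and $\bK$ differ. For almost every $t$, the minimality of $\bK$ shows that replacing $\E$ by $\bK$ outside $B_t$ raises the perimeter by at most $2\tilde h(t)$. It lowers $Q$ by at least $\lambda2^{-j-1}\tilde m_{j+1}^q$. Integrating in $t$,
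\begin{equation}\label{e:iter}
\lambda\,\tilde m_{j+1}^{\,q}\le C4^j\,\tilde m_j .
\end{equation}
Since $q<1$, this forces $\tilde m_j\to0$ if $\eps$ is small. So $\E=\bK$ outside $B_4$.

Suppose that $\E$ has no wall in $B_2$. We use the paired calibration \cite{LaMo} given by $p_{\pm i}=\pm e_i/\sqrt2$. For any partition $\F$ and almost every $t$, the divergence theorem gives
\[
\sum_k\int_{\F(k)\cap\partial B_t}p_k\cdot\nu_{B_t}=\sum_{k<l}\int_{\partial^*\F(k)\cap\partial^*\F(l)\cap B_t}(p_l-p_k)\cdot\nu_{kl}.
\]
Here $|p_l-p_k|=1$, unless $l=-k$, when it is $\sqrt2$. For $\F=\E$ and $t<2$, the right-hand side is at most $P(\E;B_t)$. For $\F=\bK^\eps$ it is at least $P(\bK^\eps;B_t)$, because $\nu_{kl}$ has the direction of $p_l-p_k$. Let $h(t)$ be the area of the part of $\partial B_t$ where $\E$ and $\bK^\eps$ differ. It follows that replacing $\E$ by $\bK^\eps$ inside $B_t$ raises the perimeter by at most $3h(t)$. Hence \eqref{e:iter} also holds for $m_j$, and $\E=\bK^\eps$ in $B_1$ if $\eps$ is small. But $\bK^\eps$ has a wall in $B_1$, a contradiction.
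\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:threshold}(ii)]
Let $z_k=(0,2^{-k})$ and $\rho_k=2^{-k}/20$, so that the balls $B_{5\rho_k}(z_k)$ are disjoint. In each of them, replace $\bK$ by the partition of Lemma~\ref{l:bump} with $\lambda=\rho_k^\alpha$, dilated by $\rho_k$. Using the symmetries of $\bK$, we arrange that each of these has a wall between the chambers $1$ and $-1$. Call $\E$ the result.

In each $B_{5\rho_k}(z_k)$, the partition $\E$ is $(C,\alpha)$-minimizing. Let $B_r(z)$ be a ball contained in none of them, and let $\F$ be a competitor in it. If $B_r(z)$ meets $B_{4\rho_k}(z_k)$, then $\rho_k\le2r$. Undo all the other replacements, in both $\E$ and $\F$, and use the minimality of $\bK$. We get
\[
P(\E;B_r(z))-P(\F;B_r(z))\le\sum_{\rho_k\le2r}\rho_k^{4+\alpha}\le Cr^{4+\alpha}.
\]
So $\E$ is $(C,\alpha)$-minimizing in $\R^5$.

Let $S$ be the interface between the chambers $1$ and $-1$, understood as the set of points of $\partial\E$ near which only these two chambers are present. By Lemma~\ref{l:infil}, $S$ meets every $\overline B_{4\rho_k}(z_k)$. It is contained in the union of these balls. So it has infinitely many components accumulating at $0$, and no path in $S$ tends to $0$. If a local homeomorphism fixing $0$ mapped the chambers to cones, the image of $S$ would be a union of rays near $0$, and such a path would exist.

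For $n>5$ we take $\E\times\R^{n-5}$. It is $(C,\alpha)$-minimizing by slicing, and the same argument applies.
\end{proof}

\end{document}
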